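\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\T{\mathbb T}
\def\O{\Omega}\def\o{\omega}\def\ve{\varepsilon}\def\one{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Quasi-periodic and finite-gap solutions of dNLS]
{When is a quasi-periodic solution of periodic dNLS a finite-gap solution?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite-gap solutions of the defocusing NLS equation on the circle are quasi-periodic in time. We prove a sharp converse, for solutions of any size. For almost every frequency vector in $\R^d$, $d\ge2$, a real analytic solution lying on an invariant torus of class $C^r$, $r>(d-1)/2$, is finite-gap. For $r=(d-1)/2$ this fails on a dense set of initial data. There are also real analytic solutions, periodic in both space and time, with infinitely many open gaps. All $L^2$ solutions of time period $T$ are finite-gap iff $2\pi T$ is rational, and for almost every $T$ all such solutions of finite energy are finite-gap. The proofs use global estimates of the frequencies as functions of the actions, obtained from the L\"owner type equation for the quasimomentum.
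\end{abstract}
\maketitle

\section{Introduction}

We study the defocusing nonlinear Schr\"odinger equation (dNLS)
$$
i\psi_t=-\psi_{xx}+2|\psi|^2\psi,\qquad \psi(\cdot,0)=q\in L^2(\T),\qquad \T=\R/\Z .
$$
It generates a continuous flow on $L^2(\T)$ \cite{B}, and by a solution we mean a trajectory of this flow. The equation has global action variables $A_n\ge0$, $n\in\Z$ \cite{GK}. The mass and the Hamiltonian satisfy (see \cite{K1}, \cite{K2})
\begin{equation}\label{H}
H_0=\int_0^1|q|^2dx=\sum A_n,\qquad
H=\int_0^1(|q'|^2+|q|^4)dx=\sum(2\pi n)^2A_n+2H_0^2-U(A),
\end{equation}
where $0\le U\le\frac43H_0^2$. Hence the frequencies are
\begin{equation}\label{Om}
\O_n=\frac{\partial H}{\partial A_n}=(2\pi n)^2+4H_0-\o_n,\qquad \o_n=\frac{\partial U}{\partial A_n}.
\end{equation}
Korotyaev \cite{K2} found the asymptotics of $U$ and $\o_n$ for small actions by means of conformal mappings. We apply his method to actions of any size in order to decide which solutions are periodic or quasi-periodic in time.

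The action $A_n$ is positive iff the $n$-th gap of the Zakharov--Shabat operator with potential $q$ is open. A solution is \emph{finite-gap} if $\supp A$ is finite, and \emph{infinite-gap} otherwise. Let $\nu\in\R^d$ have rationally independent components. A solution is \emph{quasi-periodic of class $C^r$ with frequency vector $\nu$} if
$$
\psi(\cdot,t)=\Psi(\nu t),\qquad \Psi\in C^r(\R^d/2\pi\Z^d,\ L^2(\T)).
$$
For non-integer $r$ this is the H\"older class. A solution is \emph{analytic} if it is real analytic in $(x,t)$.

Finite-gap solutions are expressed by theta functions \cite{IK}. They are analytic and quasi-periodic, with analytic $\Psi$. Our main result says when the converse holds.

\begin{theorem}\label{T1}
Let $d\ge2$. For almost every $\nu\in\R^d$ the following holds.

i) Every analytic solution which is quasi-periodic with frequency vector $\nu$, of class $C^r$ for some $r>\frac{d-1}2$, is finite-gap.

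ii) There are analytic solutions with all gaps open which are quasi-periodic with frequency vector $\nu$, of class $C^{\frac{d-1}2}$. Their initial data are dense in $H^s(\T)$ for every $s\ge0$.
\end{theorem}

An exceptional set of frequencies is necessary in i), even if $\Psi$ is analytic.

\begin{theorem}\label{T2}
Let $d\ge1$. For each $\nu$ in a residual subset of $\R^d$ there is an analytic infinite-gap solution $\Psi(\nu t)$ such that $\Psi$ is real analytic and its range is a $d$-dimensional torus. Moreover, the initial data of analytic, time-periodic, infinite-gap solutions are dense in $H^s(\T)$ for every $s\ge0$.
\end{theorem}

For periodic solutions we do not need analyticity. Let $T>0$, $\beta\in\R$. A solution is \emph{$(T,\beta)$-periodic} if $\psi(\cdot,t+T)=e^{-i\beta}\psi(\cdot,t)$. For $\beta=0$ this is the usual periodicity.

\begin{theorem}\label{T3}
i) If $2\pi T$ is rational, then every $(T,\beta)$-periodic solution is finite-gap.

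ii) Let $2\pi T$ be irrational. For every $\beta$ there are $(T,\beta)$-periodic infinite-gap solutions of any given mass $H_0>0$. For a residual set of $\beta$ there is an analytic $(T,\beta)$-periodic infinite-gap solution.

iii) Fix $\beta$. For almost every $T$, every $(T,\beta)$-periodic solution with $q\in H^1(\T)$ is finite-gap.
\end{theorem}

\noindent{\bf Remark.} 1) The closest earlier work is by G\'erard, Kappeler and Topalov \cite{GKT} on the Benjamin--Ono equation, whose frequencies are explicit affine functions of the actions. They proved the analog of Theorem \ref{T3} i). They also constructed non-smooth infinite-gap periodic solutions for irrational periods, and infinite-gap quasi-periodic solutions. They noted that such results were not known for KdV or NLS, and expected them to hold for many integrable equations. Theorem \ref{T3} i), ii) confirms this for dNLS. Our treatment of rational periods and our use of Weyl's theorem follow their proof. The main new points are the converse statements, Theorems \ref{T1} i) and \ref{T3} iii), the exact exponent $\frac{d-1}2$, and the analytic examples.

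2) For elliptic integrable equations, such as the elliptic sinh-Gordon equation, all doubly periodic solutions are of finite type \cite{PS}. By Theorem \ref{T2} this is false for dNLS.

3) Nondegeneracy of the frequencies of finite-gap KdV solutions goes back to Krichever and to Bikbaev--Kuksin \cite{BK}. Counting zeros in the gaps, as in Lemma \ref{Lnd}, comes from that theory. Convexity in the actions was studied for KdV in \cite{KoK}, \cite{Hu}, and for dNLS near $A=0$ in \cite{M}. For asymptotics of $\O_n$ see \cite{KST}. We need bounds which are uniform in the number of open gaps, and we prove them directly. Adding one mode at a time is a familiar device in KAM theory \cite{P}.

4) We do not know whether analyticity can be dropped in Theorem \ref{T1} i) when $\Psi\in C^\infty$. We do not claim that $H^1$ is optimal in Theorem \ref{T3} iii).

\smallskip
The paper is organized as follows. Section 2 collects known facts. In Section 3 we compute the Hessian of $U$. We deduce that, when the actions change, the increment of the frequency of a small high mode is nearly an \emph{average} of the increments for the other excited modes (Lemma \ref{Lav}). Section 4 contains the proofs of the theorems. Quasi-periodicity means $\O_n=p_n\cdot\nu$ with $p_n\in\Z^d$ for all open gaps. There are too many sequences $(p_n)$ for a direct Borel--Cantelli argument. Lemma \ref{Lav} shows that a rough knowledge of $\nu$ and of the sizes of the $p_n$ already determines them, and that each suitably chosen new gap confines $\nu$ to a thin layer.

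\section{Preliminaries}

We use the following facts from \cite{GK}. There is a real analytic diffeomorphism $\Phi:q\mapsto(\zeta_n)_{n\in\Z}$ of $L^2(\T)$ onto $\ell^2$ with $|\zeta_n|^2=A_n$. For integer $s\ge1$ it restricts to a real analytic diffeomorphism of $H^s(\T)$ onto $\ell^2_s=\{\zeta:\sum(1+n^2)^s|\zeta_n|^2<\infty\}$. For every finite $S\subset\Z$ the Hamiltonian is real analytic on the closed octant $[0,\infty)^S$ of actions supported in $S$. The map $\Phi$ is canonical, and for $q\in H^1$ the flow is
\begin{equation}\label{flow}
\zeta_n(t)=e^{-i\O_nt}\zeta_n(0).
\end{equation}
Multiplication of $q$ by $e^{i\beta}$ multiplies $\zeta_n$ by $e^{i\beta}$. Translation by $x$ multiplies $\zeta_n$ by $e^{\pm2\pi inx}$, where the sign is a matter of convention.

Next we recall the quasimomentum; see \cite[Sections 2--4]{K2} and \cite{KK1}, \cite{KK2}. Let $S=\supp A$ be finite and nonempty. Let $g_n=(z_n^-,z_n^+)$, $n\in S$, be the open gaps and $g$ their union. The Lyapunov function $\Delta$ is entire of exponential type $1$, and on each spectral band it varies between $-1$ and $1$. We have $\Delta=\cos k$, where $k$ maps $\C\setminus\overline g$ conformally onto $\C\setminus\bigcup_{n\in S}[\pi n-ih_n,\pi n+ih_n]$, is real on $\R\setminus \overline g$, and
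\begin{equation}\label{k}
k(z)=z-\frac{H_0}{2z}+O(z^{-2}),\qquad
\frac1{k'(z)^2}=\prod_{n\in S}\frac{(z-z_n^-)(z-z_n^+)}{(z-z_n)^2}.
\end{equation}
On $g_n$ we have $k(x\pm i0)=\pi n\pm iv(x)$. Here $v>0$, $v''<0$, $v(z_n^\pm)=0$, and $v$ attains its maximum $h_n$ at $z_n$. With $\mu_n=1/|v''(z_n)|$,
\begin{equation}\label{AU}
A_n=\frac2\pi\int_{g_n}v\,dx,\qquad U=\frac8{3\pi}\int_gv^3dx,\qquad
|g_n|\le2h_n,\qquad \mu_n\le h_n\le\sqrt{H_0}.
\end{equation}
The map $h\mapsto A$ is a real analytic diffeomorphism of $(0,\infty)^S$. The inverse function $z(k,h)$ continues by reflection through the sides of the cuts and depends analytically on $h$. It satisfies the L\"owner type equation $\partial z/\partial h_m=\mu_m/(z-z_m)$, which gives
\begin{equation}\label{dA}
\frac{\partial A_n}{\partial h_m}=2\mu_mP_{mn},\quad
P_{mn}=\frac1\pi\int_{g_n}\frac{v'(x)dx}{z_m-x},\qquad
\frac{\partial U}{\partial h_m}=\frac{8\mu_m}\pi\int_g\frac{v^2v'\,dx}{z_m-x}.
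\end{equation}

\section{The frequencies as functions of the actions}

Until the end of Lemma \ref{Lnd} the set $S=\supp A$ is finite, and vectors and matrices are indexed by $S$. We write $\one=(1,\dots,1)$.

We start with a contour identity. Let $f$ be analytic in $(\C\cup\infty)\setminus\overline g$, real on $\R\setminus\overline g$ and bounded near the points $z_n^\pm$. Assume that $f$ continues from above through each $g_n$, with no singularity except $f=i\rho_n/(z-z_n)+O(1)$, $\rho_n\in\R$. Then
\begin{equation}\label{ci}
\frac1\pi\int_g\Re f(x+i0)\frac{v'(x)dx}{z_m-x}=f(\infty)-\frac{\rho_m}{\mu_m}.
\end{equation}
Indeed, $fk'/(z-z_m)$ has integrable singularities at $z_n^\pm$. Its only pole is at $z_m$, with residue $\rho_m/\mu_m$. We integrate it over the boundary of the upper half-plane and take the imaginary part.

The choice $f=1$ gives $P\one=\one$. Integration by parts gives
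$$
P_{mn}=-c_{mn},\qquad c_{mn}=\frac1\pi\int_{g_n}\frac{v\,dx}{(x-z_m)^2}>0,\qquad m\ne n.
$$
If $u_m$ is the smallest coordinate of a vector $u$, then $u_m\ge(Pu)_m$. Hence $P$ is invertible, and $Q=P^{-1}$ has nonnegative entries and satisfies $Q\one=\one$. Put
$$
\lambda=Q^{\top}A,\qquad D=\diag(\lambda_n/\mu_n^2),\qquad R(z)=2z+\sum_{m\in S}\frac{\lambda_m}{z_m-z}.
$$
Then $\lambda_n>0$, $\sum\lambda_n=H_0$, and
\begin{equation}\label{per}
\frac1\pi\int_{g_n}Rv'dx=-A_n+(P^\top\lambda)_n=0 .
\end{equation}

\begin{lemma}\label{LB}
The matrix $B=(\partial\o_n/\partial A_m)$ is given by $B=2QDQ^\top$.
\end{lemma}

\begin{proof}
By \eqref{k} we have $R-2k=O(z^{-2})$. By \eqref{per} the function $W(z)=\int_\infty^z(R-2k)k'dz$ is single-valued off $\overline g$. It has no poles, since $k'(z_n)=0$. On $g_n$ we have $(\Re W)'=2vv'$, so $\Re W=v^2-w_n$ with a constant $w_n$. By \eqref{ci} with $f=W$ and by \eqref{dA},
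$$
8\mu_m(Pw)_m=\partial U/\partial h_m=2\mu_m(P\o)_m .
$$
Thus $\o=4w$.

Let a dot denote the derivative in a direction $\dot h$ at fixed $z$, and put $f=\dot W-(R-2k)\dot k$. This is the derivative of $W$ at fixed $k$. Near $z_n^\pm$ the function $W$ is analytic in $(k,h)$, so $f$ is bounded there. On $g_n$ we have $\dot k=i\dot v$ and $\dot v(z_n)=\dot h_n$. Hence $\Re f=-\dot w_n$ on $g_n$, $\rho_n=\lambda_n\dot h_n$ and $f(\infty)=0$. Now \eqref{ci} gives $(P\dot\o)_m=4\lambda_m\dot h_m/\mu_m$. With $\xi_m=2\mu_m\dot h_m$ this reads $P\dot\o=2D\xi$, while $\dot A=P^\top\xi$ by \eqref{dA}.
\end{proof}

\begin{lemma}\label{Lnd}
The map $A\mapsto(\O_n)_{n\in S}$ is a local diffeomorphism at each point of $(0,\infty)^S$.
\end{lemma}

\begin{proof}
The Jacobi matrix is $4\one\one^\top-B$. It is invertible unless the number
$$
4\langle B^{-1}\one,\one\rangle=2\langle D^{-1}P\one,P\one\rangle=2\sum\mu_n^2/\lambda_n
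$$
equals $1$. Let $z_*$ be an endpoint of an open gap and $R_*=R-R(z_*)$. The function $R_*v'$ is continuous on $g_n$, positive at $z_n$, and has zero integral by \eqref{per}. So $R_*$ has a zero $x_n\in g_n\setminus\{z_n\}$. By counting degrees, these points and $z_*$ are all the zeros of $R_*$. The residue theorem for the rational function $1/(k'^2R_*)$ gives
$$
\sum\frac{\mu_n^2}{\lambda_n}-\sum\frac1{v'(x_n)^2R'(x_n)}=\frac12 .
$$
Since $R'>0$ on $\R$, we get $2\sum\mu_n^2/\lambda_n>1$.
\end{proof}

In the rest of this section $\|A\|_1\le M$, and the constants $c,C>0$ depend only on $M$. Put
$$
e_n(A)=\sum_{l\in\Z}\frac{A_l}{1+(l-n)^2},\qquad\text{so that}\quad\sum_ne_n(A)\le C.
$$

\begin{lemma}\label{Le}
Let $S$ be finite and $A\in[0,\infty)^S$. Then $B_{nm}\ge0$, $cI\le B\le CI$ as a quadratic form, and
\begin{equation}\label{off}
\sum_{m\in S\setminus\{n\}}B_{nm}\le C\ve_n,\qquad
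\ve_n=\sum_{l\in S\setminus\{n\}}\frac{A_l+A_n}{(l-n)^2}\le Ce_n(A).
\end{equation}
The map $\o$ extends to all nonnegative $A\in\ell^1$, and on the ball of radius $M$
\begin{equation}\label{om}
\|\o(A)-\o(A')\|_1\le C\|A-A'\|_1,\qquad cA_n\le\o_n(A)\le Ce_n(A).
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume $A_n>0$ on $S$. On $\R$ we have $|\Delta|\le C_0=\cosh\sqrt M$. Bernstein's inequality gives $|\Delta'|,|\Delta''|\le C_0$. So every band has length at least $2/C_0$, and
$$
c_{mn}\le CA_n/(m-n)^2,\qquad 1\le P_{nn}\le C.
$$
From $\cosh v=|\Delta|$ on $g_n$ we get $\sinh h_n\le C_0\mu_n$ and $\cosh h_n-1\le C_0|g_n|^2/2$. Concavity of $v$ gives $|g_n|h_n\le\pi A_n\le2|g_n|h_n$. With \eqref{AU} this yields $cA_n\le\mu_n^2\le CA_n$. The identity $P_{nn}\lambda_n=A_n+\sum_{l\ne n}\lambda_lc_{ln}$ yields $cA_n\le\lambda_n\le CA_n$. Thus $cI\le D\le CI$.

The equations $PQ=QP=I$ read
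$$
P_{mm}Q_{mn}=\delta_{mn}+\sum_{l\ne m}c_{ml}Q_{ln},\qquad
Q_{mn}P_{nn}=\delta_{mn}+\sum_{l\ne n}Q_{ml}c_{ln}.
$$
Summing the first one over $m$, or over $n\ne m$, we get $\sum_mQ_{mn}\le C$ and $\sum_{n\ne m}Q_{mn}\le C\ve_m$. The second one then gives $\sum_{m\ne n}Q_{mn}\le C\ve_n$. By Schur's test, $\|P\|,\|Q\|\le C$ in $\ell^2$. All claims on $B$ now follow from Lemma \ref{LB}. We have $\o(0)=0$, since $0\le U\le\frac43H_0^2$. Integration along segments gives \eqref{om} for finitely supported actions, and the general case follows by density.
\end{proof}

By \eqref{om} and the continuity of the flow, \eqref{flow} holds for all $q\in L^2(\T)$, with $\O_n=(2\pi n)^2+4H_0-\o_n$. The next lemma is our main tool.

\begin{lemma}\label{Lav}
There is $J_0=J_0(M)$ with the following property. Let $A,A'\ge0$ and $\|A\|_1,\|A'\|_1\le M$. Let $S\subset\Z$ be a set with $J$ elements, $J_0\le J<\infty$. Put
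$$
y_n=\O_n(A)-\O_n(A'),\qquad Y=\max_{m\in S}|y_m|,\qquad \tau=\sum_{n\notin S}(A_n+A'_n).
$$
Then
\begin{equation}\label{av1}
|y_n|+|A_n-A_n'|\le C(Y+\tau),\qquad n\in\Z.
\end{equation}
Moreover, there are weights $\varkappa_m\in[c/J,C/J]$, $m\in S$, with sum $1$, such that
\begin{equation}\label{av2}
\Big|y_n-\sum_{m\in S}\varkappa_my_m\Big|\le C\Big(\frac1J+e_n(A+A')\Big)Y+C\tau,\qquad n\notin S .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{om}, restricting $A,A'$ to $S$ changes each $y_n$ by $O(\tau)$. So we may assume $\tau=0$. Let $x=A-A'$ and $\theta=4\sum x_m$, and let $\bar B$ be the mean of $B$ over the segment $[A',A]$. Then
\begin{equation}\label{y}
y_n=\theta-\sum_{m\in S}\bar B_{nm}x_m,\qquad n\in\Z.
\end{equation}
On $S$ write $\bar B=\diag(b_m)+N$, where $N$ has zero diagonal. By Lemma \ref{Le}, $c\le b_m\le C$ and $\|Nu\|_1\le C\|u\|_\infty$ for all $u$. Take $u_m=(\theta-y_m)/b_m$. Then $\bar B(x-u)=-Nu$, so $\|x-u\|_2\le C\|u\|_\infty$ and $\|x\|_\infty\le C(|\theta|+Y)$. Next, $b_m(x_m-u_m)=-(Nx)_m$, so $\|x-u\|_1\le C(|\theta|+Y)$. Since $\sum x_m=\theta/4$, we obtain
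$$
\Big|\sum_{m\in S}\frac{\theta-y_m}{b_m}\Big|\le C(|\theta|+Y).
$$
Put $\varkappa_m=b_m^{-1}/\sum b_l^{-1}$. Then $|\theta-\sum\varkappa_my_m|\le C(|\theta|+Y)/J$. For large $J$ this gives $|\theta|\le3Y$, and hence $\|x\|_\infty\le CY$. Both claims now follow from \eqref{y} and from \eqref{off} applied to $S\cup\{n\}$.
\end{proof}

Finally, we express the properties of a solution in terms of its actions.

\begin{lemma}\label{Lc}
i) A solution is analytic iff $\sup_ne^{\gamma n^2}A_n<\infty$ for some $\gamma>0$.

ii) If a solution is quasi-periodic of class $C^r$ with frequency vector $\nu$, then there are \emph{labels} $p_n\in\Z^d$ such that
\begin{equation}\label{lab}
\O_n(A)=p_n\cdot\nu,\qquad n\in\supp A,
\end{equation}
and $\sup|p_n|^{2r}A_n<\infty$. Conversely, \eqref{lab} and $\sum|p_n|^{2r}A_n<\infty$ imply quasi-periodicity of class $C^r$. If $\sum e^{|p_n|}A_n<\infty$, then $\Psi$ is real analytic.

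iii) A solution is $(T,\beta)$-periodic iff $T\O_n\in\beta+2\pi\Z$ for all $n\in\supp A$.
\end{lemma}

\begin{proof}
i) For an analytic solution the curve $\zeta(t)\in\ell^2$ is real analytic. So $|\O_n|^j|\zeta_n|\le C_1^{j+1}j!$ for some $C_1$ and all $j,n$. This gives the decay, since $\O_n=(2\pi n)^2+O(1)$. Conversely, the decay makes $(e^{-i\O_nt\pm2\pi inx}\zeta_n)_n\in\ell^2_1$ real analytic in $(x,t)$. We apply $\Phi^{-1}$ and evaluate the resulting $H^1$ function at $0$.

ii) If $A_n>0$, then $\zeta_n\circ\Psi$ is a continuous eigenfunction of the flow $\varphi\mapsto\varphi+\nu t$. Hence it equals $\zeta_n(0)e^{-ip_n\cdot\varphi}$, and \eqref{lab} holds. The $p$-th Fourier coefficient of $\Phi\circ\Psi\in C^r$ is $O(|p|^{-r})$ in $\ell^2$. For the converse, put $\Psi(\varphi)=\Phi^{-1}((\zeta_n(0)e^{-ip_n\cdot\varphi})_n)$.

iii) This follows from \eqref{flow}.
\end{proof}

\section{Proof of the main theorems}

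\begin{proof}[\bf Proof of Theorem \ref{T1} i)]
It suffices to treat a fixed $r>\frac{d-1}2$. Choose $\eta>0$ with $2r\ge d-1+4\eta$, and put $\sigma=d-1+3\eta$. Almost every $\nu$ satisfies, for some integer $M$,
\begin{equation}\label{dio}
|\nu|\le M,\qquad|p\cdot\nu|\ge M^{-1}|p|^{-(d-1+\eta)},\qquad p\in\Z^d\setminus\{0\}.
\end{equation}
Fix $M$. Call a pair $(\nu,A)$ admissible if $\supp A$ is infinite, \eqref{lab} and \eqref{dio} hold, and
$$
\|A\|_1\le M,\qquad A_n\le Me^{-n^2/M},\qquad|p_n|^{2r}A_n\le M .
$$
By Lemma \ref{Lc} we have to show that the vectors $\nu$ occurring in admissible pairs form a null set. In this proof the constants depend only on $M,d,r,\eta$. Note that $e_n(A)\le C/(1+n^2)$.

\emph{Step 1. Ordering of the gaps.} Define the height of $n\in\supp A$ as $\max\{|p_n|,\exp|n|^{3/2}\}$. Enumerate $\supp A$ as $n_1,n_2,\dots$ with nondecreasing heights $L_1\le L_2\le\dots$, and write $p^i=p_{n_i}$. We have $A_{n_i}\le CL_i^{-2r}\le CL_i^{-\sigma}\exp(-\eta|n_i|^{3/2})$. Therefore
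\begin{equation}\label{tail}
\sum_{l\ge i}A_{n_l}\le CL_i^{-\sigma},\qquad i\le2(\log L_i)^{2/3}+1 .
\end{equation}
By \eqref{lab} we have $|p_n|\ge cn^2-C$, and so $\max_{i\le j}|p^i|\ge cj^2-C$. Thus $|p^j|/j$ is unbounded, and infinitely many $j$ satisfy
\begin{equation}\label{rec}
|p^i|\le\frac ij|p^j|\qquad\text{for all } i\le j .
\end{equation}
For these $j$ we have $|p^j|\ge cj^2-C$.

Let $i_0\ge J_0$ be a large constant. There are countably many choices of $(n_i,p^i)_{i\le i_0}$, so we may fix one. Call $j$ \emph{good} if \eqref{rec} holds, $j>i_0$ and $|n_j|\ge i_0$. Every admissible pair has infinitely many good indices. The \emph{type} of a good index $j$ is the list
$$
n_1,\dots,n_j,\qquad\lfloor\log_2L_1\rfloor,\dots,\lfloor\log_2L_j\rfloor,\qquad\lfloor\log_2|p^j|\rfloor .
$$
Let $K\le L$ be the powers of $2$ with $K\le|p^j|<2K$ and $L\le L_j<2L$. By \eqref{tail} the number of types with given $L$ is at most $(C\log L)^{C(\log L)^{2/3}}=L^{o(1)}$. We will show that the vectors $\nu$ for which a given type occurs lie in a set of measure at most $CL^{-\eta}$. These bounds are summable over all types, so the Borel--Cantelli lemma will finish the proof.

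\emph{Step 2. The labels are locally determined.} Fix a type and divide $\R^d$ into cubes of side $\delta=K^{-d-2\eta}$. Let $(\nu,A)$ and $(\nu',A')$ have this type, with $\nu,\nu'$ in the same cube. We claim that their labels $p^i$ and $\tilde p^i$ coincide for all $i\le j$.

This holds for $i\le i_0$. Let $i_0<i\le j$, and assume the claim for all smaller indices. Apply Lemma \ref{Lav} with $S=\{n_1,\dots,n_{i-1}\}$. Here $Y\le CK\delta$, and $\tau\le CL_i^{-\sigma}$ because the $i$-th heights of the two pairs are comparable. Since $y_{n_i}=(p^i-\tilde p^i)\cdot\nu+\tilde p^i\cdot(\nu-\nu')$, estimate \eqref{av1} gives
$$
|(p^i-\tilde p^i)\cdot\nu|\le CK_i^{-(d-1+2\eta)},\qquad K_i=\min\{K,L_i\}.
$$
Also $|p^i-\tilde p^i|\le4K_i$. If $p^i\ne\tilde p^i$, then \eqref{dio} yields $K_i^\eta\le C$. For large $i_0$ this contradicts \eqref{tail} and $2K\ge cj^2-C$. The claim follows.

\emph{Step 3. The measure in one cube.} By Step 2 the unit vector $u=p^j/|p^j|$ depends only on the type and the cube. Apply \eqref{av2} with $S=\{n_1,\dots,n_{j-1}\}$ and $n=n_j$. By \eqref{rec} we have $|y_{n_i}|\le\frac ij|p^j||\nu-\nu'|$. The lower bound for the weights gives $\sum_{i<j}\varkappa_{n_i}\frac ij\le1-2c_1$ with a constant $c_1>0$. Since $y_{n_j}=p^j\cdot(\nu-\nu')$, for large $i_0$ we obtain
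$$
|u\cdot(\nu-\nu')|\le(1-c_1)|\nu-\nu'|+CK^{-1}L^{-\sigma}.
$$
This inequality extends to the closure $E$ of the set of those $\nu$ in the cube for which our type occurs. Hence every line parallel to $u$ meets $E$ in a set of diameter at most $CK^{-1}L^{-\sigma}$. By Fubini's theorem $|E|\le C\delta^{d-1}K^{-1}L^{-\sigma}$. At most $C\delta^{-d}$ cubes are involved, so the total measure is at most $CK^{d-1+2\eta}L^{-\sigma}\le CL^{-\eta}$.
\end{proof}

We construct all examples by opening one gap at a time. Fix $0<\delta<1$. Let $A^0,A^1,\dots$ be finitely supported, with $\supp A^j=\supp A^{j-1}\cup\{n_j\}$, $n_j\notin\supp A^{j-1}$, and
\begin{equation}\label{step}
|\log(A_m^j/A_m^{j-1})|\le\delta2^{-j},\qquad m\in\supp A^{j-1}.
\end{equation}
If $\sum_jA^j_{n_j}<\infty$, then $A^j$ converges in $\ell^1$. Each limit action differs from its first nonzero value by a factor at most $e^\delta$, so no gap closes. By \eqref{om}, the quantities $\o_n$ and $\O_n$ pass to the limit.

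Let $l_p(\xi)$, $p\in\Z^d$, be affine functions of $\xi\in\R^d$. A \emph{branch} consists of an open ball $O\subset\R^d$, a finite set $S\ne\emptyset$, labels $p_n$, $n\in S$, and a real analytic map $A:O\to(0,\infty)^S$ such that
$$
\O_n(A(\xi))=l_{p_n}(\xi),\qquad n\in S,\quad\xi\in O.
$$
By Lemma \ref{Lnd} every solution $(\xi,A)$ of such a system lies on a locally unique branch. Hence countably many branches contain all these solutions. Unless stated otherwise, $\xi=\nu$ and $l_p(\nu)=p\cdot\nu$.

\begin{lemma}\label{Lkh}
Let $d\ge2$ and $\theta\in C^1(O)$. For almost every $\nu\in O$, every $\epsilon>0$ and either sign, there is $p\in\Z^d\setminus\{0\}$ with $0<\pm(p\cdot\nu-\theta(\nu))<\epsilon|p|^{1-d}$.
\end{lemma}

\begin{proof}
We use Khintchine's theorem on regular systems \cite[Ch.~V, \S7]{C}. It states that for almost every $\nu$ there is $C_1$ such that, for every real $\theta$, infinitely many $p$ satisfy $|p\cdot\nu-\theta|\le C_1|p|^{1-d}$.

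Fix $\epsilon$ and a sign, and suppose that the claim fails on a set of positive measure. Take a density point $\nu_0$ of this set to which Khintchine's theorem applies. Take large $p$ with $|p\cdot\nu_0-\theta(\nu_0)|\le C_1|p|^{1-d}$. On the ball $|\nu-\nu_0|\le2(C_1+\epsilon)|p|^{-d}$ the function $p\cdot\nu-\theta(\nu)$ has gradient $p+O(1)$. So the required inequality holds on a fixed positive proportion of this ball. This contradicts the choice of $\nu_0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1} ii)]
Apply Lemma \ref{Lkh} to $\theta(\nu)=\O_n(A(\nu))$ for each of the countably many branches and each $n\notin S$. Fix a rationally independent $\nu$ outside the resulting null set.

Let $q\in H^s$, where we may take $s$ to be an integer, and put $M=H_0(q)+1$. Approximate $\Phi(q)$ in $\ell^2_s$ by a finitely supported sequence with at least $J_0(M)$ nonzero terms. The group $\nu\cdot\Z^d$ is dense in $\R$. So by Lemma \ref{Lnd} we can arrange that the actions $A^0$ of this sequence satisfy \eqref{lab}.

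Suppose that $A^{j-1}$ satisfies \eqref{lab}, and let $n$ be an integer of least modulus outside $S=\supp A^{j-1}$. By Lemma \ref{Lnd} and the implicit function theorem there is a curve $A(a)$, $0\le a\le a_0$, supported in $S\cup\{n\}$, with $A(0)=A^{j-1}$, $A_n(a)=a$ and constant $\O_m$, $m\in S$. Let $G(a)=\O_n(A(a))$. Estimate \eqref{av1} for the set $S\cup\{n\}$ gives $|G(a)-G(0)|\ge ca$. By the choice of $\nu$, for every small $\epsilon$ there are $p\ne0$ and $0<a\le C\epsilon|p|^{1-d}$ with $G(a)=p\cdot\nu$. Put $A^j=A(a)$ and $p_n=p$. We take $\epsilon$ so small that \eqref{step} holds and $(e^{n^2}+|p|^{d-1})a\le\delta2^{-j}$.

The limit $A$ has support $\Z$ and satisfies \eqref{lab}. Also $\sum(e^{n^2}+|p_n|^{d-1})A_n<\infty$, so Lemma \ref{Lc} applies. Keep the arguments of the initial coordinates $\zeta_n$. Then, as $\delta\to0$, the resulting sequence tends to the initial one in $\ell^2_s$.
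\end{proof}

\begin{lemma}\label{Lba}
Assume that for every branch there are $n\notin S$ and $p$ such that $\O_n(A(\xi))-l_p(\xi)$ changes sign on $O$. Fix a branch and $0<\delta<1$. Then for each $\xi$ in a residual subset of $O$ there are actions $\tilde A$ with infinite support and labels extending the given ones, such that $\O_n(\tilde A)=l_{p_n}(\xi)$ on $\supp\tilde A$ and
$$
\max_{m\in S}|\log(\tilde A_m/A_m(\xi))|\le\delta,\qquad\sum_{n\notin S}e^{n^2+|p_n|}\tilde A_n\le3\delta .
$$
\end{lemma}

\begin{proof}
Consider any branch and any $j\ge1$. Join two points with opposite signs by a segment. Along this segment the implicit function theorem gives a continuous family $A(\xi,a)$, $0\le a\le a_0$, with $A_n=a$ and unchanged $\O_m$, $m\in S$. For small $a>0$ the sign change persists. So $\O_n(A(\xi_*,a))=l_p(\xi_*)$ at some point $\xi_*$ of the segment. By Lemma \ref{Lnd} this solution lies on a branch with support $S\cup\{n\}$ over a small ball in $O$. If $a$ and the ball are small, then \eqref{step} and $e^{n^2+|p|}A_n\le\delta2^{-j}$ hold on the whole ball. We call such a branch a child.

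The hypothesis also applies to the restriction of a branch to any smaller ball. Hence a maximal family of children with disjoint balls covers an open dense subset of $O$. Starting from the given branch, we repeat this for $j=1,2,\dots$. A residual set of points $\xi$ is covered in every generation. Each of them determines a sequence $A^j(\xi)$, and we take its limit.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
We check the hypothesis of Lemma \ref{Lba}. Take $\nu^\pm\in O$ whose first components have the same sign, with $0<|\nu_1^-|<|\nu_1^+|$. Recall that $\O_n=(2\pi n)^2+O(1)$. So for large $n$ there is $p=(m,0,\dots,0)$ with $p\cdot\nu^-<\O_n(A(\nu^-))$ and $p\cdot\nu^+>\O_n(A(\nu^+))$.

Next, every rationally independent $\nu$ lies in the ball of a branch whose labels span $\R^d$. For $d=1$ take $S=\{0\}$, where $\O_0=2A_0$. For $d\ge2$ take $S=\{1,\dots,d\}$, and choose $p_n$ congruent modulo $2$ to the $n$-th basis vector. This is possible because the range of $(\O_n)_{n\in S}$ is open and $2\nu\cdot\Z^d$ is dense. Lemmas \ref{Lba} and \ref{Lc} now give the first claim.

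Finally, let $d=1$. The vector $(\O_n)_{n\in S}$ of any finite-gap solution is a limit of points of $\nu\Z^S$ as $\nu\to0$. By Lemma \ref{Lnd}, finite-gap data lying on branches are therefore dense in $H^s$. It remains to apply Lemma \ref{Lba} with small $\delta$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3} i), ii)]
i) By \eqref{Om} and Lemma \ref{Lc}, for $n\in\supp A$ we have
$$
T\o_n\in4TH_0-\beta+2\pi(2\pi Tn^2+\Z).
$$
If $2\pi T$ is rational, these numbers lie in one arithmetic progression. By \eqref{om} they are positive and tend to $0$ as $|n|\to\infty$. So $\supp A$ is finite.

ii) Let $M>0$ be the given mass, and put $X_n=(2\pi n)^2+4M-(\beta+2\pi\Z)/T$. We need $A$ with infinite support such that $\|A\|_1=M$ and $\o_n(A)\in X_n$ on $\supp A$. By Weyl's equidistribution theorem, every interval meets $X_n$ for infinitely many $n>0$.

Start from $A^0=0$. Suppose that $\o_m(A^{j-1})\in X_m$ on $S=\supp A^{j-1}$ and that $\gamma=M-\|A^{j-1}\|_1>0$. For $n\notin S$ let $A_n=a$ grow from $0$ to $\gamma/2$, keeping $\o_m$, $m\in S$, fixed. In block notation this means $dA_S/da=-B_{SS}^{-1}B_{Sn}$. By Lemma \ref{Le} the right side tends to $0$ uniformly as $n\to\infty$. So for large $n$ the curve exists, stays in the ball $\|A\|_1\le M$, and changes the old actions by $o(1)$.

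The derivative $d\o_n/da$ is a Schur complement of $B$, so it lies in $[c,C]$. At $a=0$ we have $0\le\o_n=o(1)$. Hence $\o_n$ takes every value in $[c\gamma/4,c\gamma/2]$, and does so at a point $a\ge c\gamma/(8C)$. Choose a large $n$ such that $X_n$ meets this interval. We get $A^j$ satisfying \eqref{step}, with $\o_m(A^j)\in X_m$ on its support and
$$
0<M-\|A^j\|_1\le\Big(1-\frac c{16C}\Big)\gamma .
$$
The limit has the required properties.

For the last claim use Lemma \ref{Lba} with $\xi=\beta$ and $l_p(\beta)=(2\pi p+\beta)/T$, $p\in\Z$. Branches with $S=\{0\}$ cover all $\beta$. On any branch the function $\theta(\beta)=4TH_0-\beta$ is not constant. Otherwise all $\o_m$, $m\in S$, would be constant, and so would $A$, since $B>0$. This contradicts $\O_m=l_{p_m}(\beta)$. Now
$$
T(\O_n-l_p)=\theta(\beta)+2\pi(2\pi Tn^2-p)+o(1),\qquad n\to\infty.
$$
By Weyl's theorem this changes sign for suitable $n,p$. Lemmas \ref{Lba} and \ref{Lc} finish the proof.
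\end{proof}

For the last statement we need an arithmetic lemma. Let $\|x\|_\Z$ be the distance from $x$ to $\Z$.

\begin{lemma}\label{Lar}
For almost every $\alpha$ and every $C_1$ there are only finitely many triples of integers $0<l<m<n$ with
$$
lm>n^{21/20},\qquad\|\alpha(m^2-l^2)\|_\Z\le C_1l^{-2},\qquad\|\alpha(n^2-m^2)\|_\Z\le C_1m^{-2}.
$$
\end{lemma}

\begin{proof}
Fix an integer $C_1$, let $\alpha\in[0,1]$, and put $\delta_1=C_1l^{-2}$, $\delta_2=C_1m^{-2}$. Write $m^2-l^2=ta$ and $n^2-m^2=tb$ with coprime $a,b$. There are integers $u,w$ with $|ta\alpha-u|\le\delta_1$ and $|tb\alpha-w|\le\delta_2$. Hence $|bu-aw|\le\kappa$, where $\kappa=b\delta_1+a\delta_2$.

Let $\kappa\ge1$. The integer $bu-aw$ takes at most $3\kappa$ values. Each value determines $(u,w)$ modulo $(a,b)$, and so confines $t\alpha$ modulo $1$ to an interval of length $2\min\{\delta_1/a,\delta_2/b\}$. Thus $\alpha$ lies in a set of measure at most $12\delta_1\delta_2$. Since $\sum_{l,m}(lm)^{-2+20/21}<\infty$, for almost every $\alpha$ only finitely many such triples occur.

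Let $\kappa<1$. Then $bu=aw$, so $\|t\alpha\|_\Z\le\delta_2/b$. For almost every $\alpha$ we have $\|t\alpha\|_\Z\ge c(\alpha)t^{-9/8}$ for all $t\ge1$. As $t\le m^2/a$, we get $ab\le C(\alpha)m^{1/4}$. Since $n<m^2$, this gives $ab\le m^{1/3}$ for all but finitely many triples. For given $a,b,m$ we have
$$
(an)^2+abl^2=a(a+b)m^2 .
$$
An imaginary quadratic field has at most $6\tau(X)$ integers of norm $X$, where $\tau$ is the divisor function. So this equation has $m^{o(1)}$ solutions $(l,n)$. Each triple confines $\alpha$ to a set of measure at most $2\delta_2$, and $\sum_mm^{1/3+o(1)-2}<\infty$. The Borel--Cantelli lemma applies again.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3} iii)]
Put $\nu=2\pi/T$ and $\alpha=2\pi T$. Periodicity means $\O_n=(p_n+\frac\beta{2\pi})\nu$ on $\supp A$, with $p_n\in\Z$. Fix $M$. It suffices to consider infinite-gap solutions with $M^{-1}\le\nu\le M$ and $\sum(1+n^2)A_n\le M$, where $\alpha$ is as in Lemma \ref{Lar}. By \eqref{om},
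$$
0\le\o_n\le Ce_n(A)\le C/(1+n^2),\qquad p_n=\alpha n^2+O(1).
$$
Let $N_1<N_2<\dots$ be the positive values of $|n|$ on $\supp A$, and put $x_i=\log N_i$. Subtracting two of the equations, we get $\|\alpha(N_{i+1}^2-N_i^2)\|_\Z\le CN_i^{-2}$. By Lemma \ref{Lar} there is $i_0$ with
\begin{equation}\label{fib}
x_{i-1}+x_i\le\tfrac{21}{20}x_{i+1},\qquad i\ge i_0-1 .
\end{equation}
We may take $i_0$ large in terms of $M,\beta$. The \emph{$j$-th chain} of the solution is the list of the pairs $(n,p_n)$ with $n\in\supp A$, $|n|\le N_j$. By countability we may fix $i_0$ and the $i_0$-th chain.

Consider two solutions with the same $j$-th chain, $j\ge i_0$. Apply \eqref{av2} with $S=\{m\in\supp A:|m|<N_j\}$ and $|n|=N_j$. Here $\tau\le2MN_j^{-2}$, $Y\le CN_j^2|\nu-\nu'|$ and $|y_n|\ge cN_j^2|\nu-\nu'|$. By \eqref{fib}, all but two elements of $S$ have modulus at most $N_j^{21/40}$. Since the weights are at most $C/j$, for large $i_0$ we get $|y_n|\le\frac12|y_n|+C\tau$. Thus
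\begin{equation}\label{len}
|\nu-\nu'|\le CN_j^{-4}.
\end{equation}
It follows that, for given $N_{j+1}$, a $j$-th chain has at most $C(1+N_{j+1}^2N_j^{-4})$ continuations. Indeed, the new labels equal $4\pi^2N_{j+1}^2/\nu+O(1)$, and if there are two of them, they differ by $O(1)$.

From now on constants may depend on the fixed initial chain. For given $N_1,\dots,N_j$ the possible $\nu$ lie in a set of measure at most
\begin{equation}\label{mes}
\frac{C^je^{E_j-4x_j}}{N_1\cdots N_j},\qquad E_j=X+2\sum_{i=i_0}^{j-1}(x_{i+1}-2x_i)_+,\qquad X=\sum_{i\le j}x_i .
\end{equation}
By \eqref{fib} we have $(x_{i+1}-2x_i)_+\le\frac{21}{20}x_{i+1}-x_i-x_{i-1}$. Summing, and using $X\ge x_j+x_{j-1}$, we find
$$
E_j\le4x_j+2x_{j-1}-\tfrac9{10}X+C\le3.1\,x_j+1.1\,x_{j-1}+C .
$$
Every solution has infinitely many $j$ with $x_{j-1}\le\frac23x_j$. Otherwise $x_{i-1}+x_i>\frac{10}9x_{i+1}$ for large $i$, contrary to \eqref{fib}. For these $j$ we have $E_j\le3.9\,x_j+C$.

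Finally, \eqref{fib} gives $j=O(\log\log N_j)$. So the sum of $C^j/(N_1\cdots N_{j-1})$ over all sequences ending with $N_j=N$ is $N^{o(1)}$. Hence the sum of \eqref{mes} over all sequences with $x_{j-1}\le\frac23x_j$ is at most $\sum_NN^{-1.1+o(1)}<\infty$. By the Borel--Cantelli lemma the possible $\nu$ form a null set.
\end{proof}

\end{document}
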